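# The RO(G)-graded cohomology of a point up to F-isomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite group we determine the mod $p$ Bredon cohomology ring of a point, graded by virtual representations, up to nilpotents and $p$-th powers. For $(\mathbb Z/p)^n$ the answer is a regraded Cox ring of the blow-up of $\mathbb P^{n-1}$ at all its $\mathbb F_p$-points. It determines the effective cone of $\overline M_{0,n+1}$. For every finite $p$-group, apart from five $2$-groups, we decide whether the ring is finitely generated modulo nilpotents.

## 1. Introduction

### The problem and earlier work

Describing the $RO(G)$-graded cohomology ring of a point is a long-standing problem. The best previous results are of two kinds.

**All degrees, for special groups.**

- Zhang [Zh] computes the integral ring for cyclic groups, after partial results including [DH].
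- For the Klein four-group, Holler–Kriz [HK] computed the groups, and Ellis-Bloor [EB] and Deng–Voineagu [DV] studied the ring. Deng and Voineagu show that its non-nilpotent part is generated by nine classes.
- Ghosh–Kumar [GK] treat $C_p\times C_p$.
- Hogle–May–Zou [HMZ] prove self-injectivity for finite subgroups of $SO(3)$.

**More groups, for actual representations only** (the *positive cone*).

- For $(\mathbb Z/2)^n$ this subring was computed by Holler–Kriz [HK] and Hausmann–Schwede [HS].
- Building on Balmer–Gallauer [BG] and Miller [Mi], Gómez–Miller [GM] prove finite generation of such rings for all finite groups. They also identify the Balmer spectrum of permutation modules with the Proj of one of them.

To my knowledge, no description covering the degrees of mixed sign was known for general $G$, or even for $(\mathbb Z/2)^3$ modulo nilpotents. We give one, in the sense in which Quillen [Q] described ordinary group cohomology.

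### Conventions

Fix a prime $p$. Representations and their dimensions are real if $p=2$ and complex if $p$ is odd. Let $\Lambda(G)$ be their Grothendieck group, and put
$$R(G)=\bigoplus_{\alpha\in\Lambda(G)}H_G^\alpha(\mathrm{pt};\underline{\mathbb F}_p).$$
Automorphisms of representations act trivially on these groups, so $R(G)$ is a strictly commutative graded ring.

For $p=2$ it is the whole $RO(G)$-graded ring. For odd $p$, the square of every homogeneous $RO(G)$-graded class lies in a complex degree. If $G$ is an odd $p$-group, classes of odd real dimension square to zero, and $R(G)$ is a Laurent polynomial ring over the even part of the $RO(G)$-graded ring.

A map of graded $\mathbb F_p$-algebras is an *F-isomorphism* if its kernel is nil and every homogeneous element of the target has a $p^k$-th power in the image, for some $k$.

### Results

Let $E=(\mathbb Z/p)^n$ and $S=\operatorname{Sym}(E^*)=H^*(E;\mathbb F_p)/\mathrm{nil}$. We identify characters $\lambda$ of $E$ with linear forms. A subgroup $L$ of order $p$ is a point of $\mathbb P^{n-1}(\mathbb F_p)$. Define a graded ring $N(E)$ by
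$$N(E)_\alpha=\{f\in S\text{ homogeneous of degree }\dim\alpha:\ \operatorname{mult}_L f\ge\dim\alpha^L\text{ for all }L\}.$$
Passing to Borel cohomology, applying the Thom isomorphism and killing nilpotents defines multiplicative maps $\beta:R(E)_\alpha\to S_{\dim\alpha}$.

**Theorem A.** *The map $\beta$ lands in $N(E)$, and $\beta:R(E)\to N(E)$ is an F-isomorphism. In particular $R(E)/\mathrm{nil}$ is a domain.*

For example, the class $\kappa_1$ of [DV] corresponds to $f=1$ in degree $\lambda_2+\lambda_3-\lambda_1-1$.

Let $B\le E$, and let $m_\lambda$ be the multiplicity of $\lambda$ in $\alpha$. Define $\psi^B:N(E)_\alpha\to N(E/B)_{\alpha^B}$ by
$$(\psi^Bf)(x)=\frac{f}{\chi}(x+tv)\Big|_{t=\infty},\qquad \chi=\prod_{\lambda|_B\ne0}\lambda^{m_\lambda},$$
with $v\in B\otimes\overline{\mathbb F}_p$ generic. We check in §4 that this is well defined.

A *section* of $G$ is a pair $(H,K)$ of $p$-subgroups with $K\trianglelefteq H$ and $H/K$ elementary abelian, possibly trivial. Let $\mathcal N(G)_\alpha$ consist of the families $f_{H,K}\in N(H/K)_{\alpha^K}$ such that:

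1. the family is invariant under conjugation;
2. $f_{H',K}$ is the restriction of $f_{H,K}$ for $K\le H'\le H$;
3. $f_{H,K'}=\psi^{K'/K}f_{H,K}$ for $K\le K'\le H$.

**Theorem B.** *For every finite group $G$ there is a natural F-isomorphism $R(G)\to\mathcal N(G)$.*

For $n\ge3$, let $X_n$ be the blow-up of $\mathbb P^{n-1}$ at all its $\mathbb F_p$-points. Write $h$ for the hyperplane class and $e_L$ for the exceptional classes. Then
$$N(E)_\alpha=H^0(X_n,\delta\alpha),\qquad \delta\alpha=(\dim\alpha)\,h-\sum_L(\dim\alpha^L)\,e_L.$$
The image of $\delta$ has finite index in $\operatorname{Pic}X_n$. Indeed $\delta(1)=h-\sum e_L$, and $\delta\operatorname{Ind}_L^E(\lambda-1)=p^{n-1}e_L$ for a nontrivial character $\lambda$ of $L$.

So $N(E)$ is a regrading of a finite-index part of $\operatorname{Cox}(X_n)=\bigoplus_DH^0(X_n,D)$. Cox rings of such blow-ups are the invariant rings in Nagata's construction for Hilbert's fourteenth problem (see [SX]).

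**Theorem C.** *For $n\ge4$ there is an injection $\iota:\operatorname{Pic}\overline M_{0,n+1}\to\operatorname{Pic}X_n$ with multiplicative isomorphisms $H^0(\overline M_{0,n+1},D)\cong H^0(X_n,\iota D)$ in characteristic $p$. Hence $D$ has an effective multiple if and only if $R(E)$ has a non-nilpotent class in some degree $\alpha$ with $\delta\alpha$ a positive multiple of $\iota D$.*

**Theorem D.** *Let $G$ be a finite $p$-group. The algebra $R(G)/\mathrm{nil}$ is finitely generated if $G$ is elementary abelian of rank at most $2$, or is $(\mathbb Z/2)^3$ or $(\mathbb Z/3)^3$. It is not finitely generated in any other case, except possibly for $(\mathbb Z/2)^n$ with $4\le n\le8$.*

We leave those five groups undecided. We also do not compute the additive structure of the nilradical or the exact image of $\beta$.

### Method

The starting idea comes from [DV, §4.3]. There a class $\kappa_2$ is inverted, and multiplication by a high power of it moves any element into a cone where the answer is known.

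We do this with one class $s_K$ for each subgroup $K$. Each localization is then determined by the positive cone. The obstructions to gluing the localizations disappear after taking $p$-th powers, as in [Q] and [MNN].

## 2. Preliminaries

Let $\mathbb H=H\underline{\mathbb F}_p$. Compact $\mathbb H$-modules form the tensor triangulated category $\mathcal K(G)$, the bounded homotopy category of summands of finite permutation $\mathbb F_pG$-modules [Fu]. The module $S^V\wedge\mathbb H$ corresponds to the reduced cellular chain complex $C(V)$ of $S^V$. Thus
$$R(G)_\alpha=\operatorname{Hom}(\mathbb 1,C(\alpha))=H_0(C(\alpha)^G).$$

For a normal $p$-subgroup $K\trianglelefteq H$, the Brauer quotient is a tensor triangulated functor $\Psi^K:\mathcal K(H)\to\mathcal K(H/K)$ sending $\mathbb F_p[Y]$ to $\mathbb F_p[Y^K]$ [BG]. It induces multiplicative maps $R(H)_\alpha\to R(H/K)_{\alpha^K}$. These are transitive, commute with restriction and conjugation, and are left inverse to inflation. They send the Euler class $a_V\in R(H)_V$ to $a_{V^K}$.

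For a section $\sigma=(H,K)$ put $\Psi_\sigma=\Psi^K\circ\operatorname{res}_H$. We use two known facts.

**(F1)** ([Bo], [BG].) If $X\in\mathcal K(G)$ and $\Psi_{(K,K)}X=0$ for all $p$-subgroups $K$, then $X=0$.

**(F2)** (Surjectivity in the colimit theorem of [BG].) Every prime tensor ideal of $\mathcal K(G)$ is the preimage of a prime tensor ideal under some $\Psi_\sigma$.

Call $\alpha\in\Lambda(G)$ *positive* if every nontrivial irreducible has multiplicity $\ge0$ in it. Call it *ample* if all these multiplicities are $>0$.

Now let $G$ be a $p$-group, $K\le G$, and $U$ a nontrivial irreducible representation. Sum the fundamental cycles of the distinct translates of $S^{U^K}$ in $S^U$. This invariant cycle defines a class
$$\theta_{K,U}\in R(G)_{U-\dim U^K},$$
a version of Miller's forerunners [Mi].

A top cell of a translate is fixed by $K$ only if that translate is $S^{U^K}$ itself. So $\Psi_{(K,K)}\theta_{K,U}$ is the fundamental class, which is an isomorphism in $\mathcal K(1)$. Put $s_K=\prod_U\theta_{K,U}$. Its degree is ample. By (F1),
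$$\bigotimes_K\operatorname{cone}(\theta_{K,U})=0\quad\text{for each }U,\qquad \bigotimes_K\operatorname{cone}(s_K)=0.\tag{1}$$

The next lemma is due to Gómez–Miller [GM]. We include a proof because our grading differs from theirs.

**Lemma 1.** *Let $P=\bigoplus_VH_*(C(V)^G)$, where $V$ runs over representations with $V^G=0$. Then $P$ is a finite module over the polynomial ring on the $\theta_{K,U}$.*

*Proof.* For a set $I$ of nontrivial irreducibles and $X\in\mathcal K(G)$, put
$$M_I(X)=\bigoplus_{V\in\mathbb NI}H_*\big((C(V)\otimes X)^G\big).$$
We show by induction on $|I|$ that this is finite over the polynomial ring on the $\theta_{K,U}$ with $U\in I$. The case $I=\emptyset$ is clear.

Fix $U\in I$ and $\theta=\theta_{K,U}$. In $M_I(X)/\theta M_I(X)$, the part where $U$ occurs in $V$ is a submodule. By the long exact sequence it embeds in $M_I(X\otimes\operatorname{cone}\theta)$. The quotient by this submodule is $M_{I\setminus\{U\}}(X)$.

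So if $M_I(X\otimes\operatorname{cone}\theta)$ is finite, then so is $M_I(X)/\theta M_I(X)$. Then $M_I(X)$ is finite by the graded Nakayama lemma. Now start from $X\otimes\bigotimes_K\operatorname{cone}(\theta_{K,U})=0$ and remove the cones one at a time. ∎

## 3. From ample degrees to all degrees

For a $\Lambda(G)$-graded commutative $\mathbb F_p$-algebra $T$, let $T_{\rm perf}$ be its colimit along Frobenius. It is graded by $\Lambda(G)[1/p]$. Perfection commutes with finite limits. A map is an F-isomorphism exactly when its perfection is an isomorphism.

For a commutative algebra $A$ in the $\infty$-category of $\mathbb H$-modules, put $R(A)=\bigoplus_\alpha[S^0,S^\alpha\wedge A]^G$.

**Lemma 2.** *The functor $A\mapsto R(A)_{\rm perf}$ preserves finite limits. In particular:*

(a) *Let $s_1,\dots,s_r\in R(G)$ be homogeneous with $\bigotimes_i\operatorname{cone}(s_i)=0$, and put $s_J=\prod_{i\in J}s_i$. Then*
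$$R(G)_{\rm perf}=\lim_{J\ne\emptyset}R(G)[s_J^{-1}]_{\rm perf}.$$

(b) *Let $Y$ be a finite $G$-complex with $Y^G=\emptyset$ and with $Y^H$ nonempty and connected for all $H<G$. In degrees from $\Lambda(G)$, the restriction map*
$$H_G^\star(Y)\to\lim_{G/H,\ H<G}R(H)$$
*is an F-isomorphism.*

*Proof.* Let $A=A_1\times_{A_0}A_2$. By Mayer–Vietoris, $R(A)\to R(A_1)\times_{R(A_0)}R(A_2)$ is onto, and its kernel $I$ is the image of the connecting map. That map is $R(A)$-linear, and $I$ acts as zero on the homotopy of $A_0$. Hence $I^2=0$. So the functor preserves pullbacks. It preserves the terminal object, and therefore all finite limits.

(a) The telescope $\mathbb H[s^{-1}]$ is a commutative algebra with $R(\mathbb H[s^{-1}])=R(G)[s^{-1}]$. The total fibre of the cube $J\mapsto\mathbb H[s_J^{-1}]$ is the tensor product of the fibres of the maps $\mathbb H\to\mathbb H[s_i^{-1}]$. The $i$-th fibre is built by colimits from twists of $\operatorname{cone}(s_i)$. So the total fibre vanishes, and the cube is a limit diagram.

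(b) For any finite $G$-complex $Y$, restriction to orbits maps $R(F(Y_+,\mathbb H))_{\rm perf}$ to the ring of natural transformations $\pi_0(Y^H)\to R(H)_{\rm perf}$ on the orbit category. Both sides send homotopy pushouts to pullbacks, and they agree on orbits and on $\emptyset$. So they always agree, and (b) is a special case. ∎

**Proposition 3.** *Let $G$ be a $p$-group and $\varphi:R(G)\to T$ a map of commutative graded rings. Assume:*

(i) *in ample degrees, elements of $\ker\varphi$ are nilpotent and elements of $T$ have a $p^k$-th power in the image;*

(ii) *a homogeneous element of $T$ that is killed by a power of every $\varphi(s_K)$ is nilpotent.*

*Then $\varphi$ is an F-isomorphism.*

*Proof.* Multiplying by a high power of any $s_K$ makes any degree ample. So by (i), $\varphi[s_J^{-1}]$ is an F-isomorphism for every nonempty set $J$ of subgroups. By (1) and Lemma 2(a), the composite
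$$R(G)_{\rm perf}\to T_{\rm perf}\to\lim_JT[s_J^{-1}]_{\rm perf}$$
is an isomorphism. The second map is injective by (ii). So the first is an isomorphism. ∎

## 4. Proof of Theorem A

For $G=E$, the class $\theta_{K,\lambda}$ is the Euler class $a_\lambda$ if $\lambda|_K\ne0$. Otherwise it is the orientation class $u_\lambda\in R(E)_{\lambda-1}$. We have $\beta(a_\lambda)=\lambda$ and $\beta(u_\lambda)=1$, and both lie in $N(E)$.

**Step 1: $\beta$ lands in $N(E)$.** Let $z\in R(E)_\alpha$ with $\alpha$ positive. By Lemma 1 there is an equation
$$z^r+c_1z^{r-1}+\dots+c_r=0,$$
where $c_i$ has degree $i\alpha$ and is a polynomial in the $a_\lambda$ and $u_\lambda$. Suppose $\operatorname{mult}_L\beta(z)<\dim\alpha^L$. After applying $\beta$, the first term then has strictly smaller multiplicity at $L$ than all the others, which is impossible.

For general $\alpha$, apply this to $zs_L^m$ with $m\gg0$. This suffices because $\beta(s_L)$ does not vanish at $L$ and the degree of $s_L$ has $L$-fixed dimension $0$.

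**Step 2: in positive degrees the kernel is nil.** It suffices to show, for an actual representation $V$, that $H_E^{V+*}(\mathrm{pt})$ injects into Borel cohomology. Here $*$ runs over all real dimensions. The induction follows [HS], and is on $|E|$ and then on $\dim V$.

The case of trivial $V$ is clear. Otherwise write $V=V'\oplus\lambda$ with $\lambda\ne0$, and put $K=\ker\lambda$. There is an exact sequence
$$H_E^{V'+*}(\mathrm{pt})\xrightarrow{a_\lambda}H_E^{V+*}(\mathrm{pt})\to H_E^{V+*}(S(\lambda)).$$

We claim that the third group injects into its Borel version. For $p=2$ it is $H_K^{V+*}(\mathrm{pt})$, and induction applies.

For odd $p$, the circle $S(\lambda)$ has one cell of type $E/K$ in each of dimensions $0$ and $1$. So the group is an extension of the kernel of $1-g$ on $H_K^{V+*}(\mathrm{pt})$ by a shift of its cokernel, where $g$ generates $E/K$. The element $g$ acts trivially on the Borel cohomology of $K$, and hence by induction on $H_K^{V+*}(\mathrm{pt})$. The claim now follows from the five lemma.

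A class that vanishes in Borel cohomology is therefore of the form $a_\lambda z'$. Since $\lambda$ is not a zero divisor in $H^*(E;\mathbb F_p)$, the class $z'$ also vanishes there. So $z'=0$ by induction.

**Step 3: in positive degrees $\beta$ is onto $N(E)$.** Let $\deg_Lf$ be the degree in $t$ of $f(x+tv)$, where $v$ spans $L$. It is additive on products, and for a form it equals $\deg f-\operatorname{mult}_Lf$. For $\alpha=\lambda_1+\dots+\lambda_r-d$, the conditions defining $N(E)_\alpha$ read
$$\deg_Lf\le\#\{i:\lambda_i|_L\ne0\}\quad\text{for all }L.\tag{2}$$

We show that a form satisfying (2) is a linear combination of products $\prod_{i\in I}\lambda_i$. These products are the images of the monomials $\prod_{i\in I}a_{\lambda_i}\prod_{i\notin I}u_{\lambda_i}$. The argument is the usual deletion–restriction induction for power ideals [AP].

Induct on $r$, for all $E$ at once. If $r=0$, then $f$ is constant. Otherwise put $K=\ker\lambda_r$. The restriction $f|_K$ satisfies (2) for the nonzero restrictions of $\lambda_1,\dots,\lambda_{r-1}$. So some combination $g$ of subproducts of $\lambda_1\cdots\lambda_{r-1}$ satisfies $f-g=\lambda_rf'$ for a form $f'$. By additivity, $f'$ satisfies (2) for $\lambda_1,\dots,\lambda_{r-1}$, and induction applies again.

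**Conclusion.** Steps 2 and 3 give condition (i) of Proposition 3. Condition (ii) holds because $N(E)$ is a domain and $\beta(s_K)\ne0$. This proves Theorem A. ∎

**Lemma 4.** *The map $\psi^B$ is well defined, and $\beta\Psi^B=\psi^B\beta$.*

*Proof.* Multiplying $f$ by the element $\beta(s_B)$ of $N(E)$ does not change $f/\chi$. Also $\beta\Psi^B(s_B)=1$. So to prove that the value at $t=\infty$ exists and that the formula holds, we may assume $\alpha$ is positive.

By Step 3, $f/\chi$ is then a linear combination of fractions. Each numerator is a product of linear forms vanishing on $B$, and each denominator is a product of linear forms not vanishing on $B$. So the value at $t=\infty$ exists. It is a polynomial on $E/B$, independent of $v$ and multiplicative in $f$.

If $\lambda|_B\ne0$, both $\beta\Psi^B$ and $\psi^B\beta$ send $(a_\lambda,u_\lambda)$ to $(1,0)$. Otherwise both send it to $(\lambda,1)$. By Steps 2 and 3, every class of positive degree is a polynomial in these classes plus a nilpotent. This proves the formula.

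Finally, by Theorem A some power of $\psi^Bf$ lies in $N(E/B)$. Hence so does $\psi^Bf$. ∎

## 5. Proof of Theorem B

Let $\mathcal L(G)_\alpha$ consist of the families $z_{H,K}\in R(H/K)_{\alpha^K}$ that are compatible with conjugation, restriction and Brauer quotients. Perfection commutes with finite limits, so Theorem A and Lemma 4 give an F-isomorphism $\mathcal L(G)\to\mathcal N(G)$. It remains to prove that
$$\Psi=(\Psi_\sigma)_\sigma:R(G)\to\mathcal L(G)$$
is an F-isomorphism.

In each degree, both sides are the limits of their values on the orbit category of $p$-subgroups of $G$. For $\mathcal L$ this follows from the definition. For $R$ it is the stable element formula for cohomological Mackey functors over $\mathbb F_p$.

So we may assume that $G$ is a $p$-group, and we induct on $|G|$. If $G$ is elementary abelian, $\Psi$ is an isomorphism. Otherwise we verify the hypotheses of Proposition 3.

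**The kernel is nil.** Suppose $\Psi(z)=0$. Then every $\Psi_\sigma\operatorname{cone}(z)$ has an invertible summand. By (F2), $\operatorname{cone}(z)$ lies in no prime ideal, so it generates $\mathcal K(G)$ as a thick tensor ideal. Since $\mathbb H[z^{-1}]\otimes\operatorname{cone}(z)=0$, we get $\mathbb H[z^{-1}]=0$. Thus $z$ is nilpotent.

**Condition (ii).** By (1), the cones of the classes $\Psi_\sigma(s_K)$ have zero tensor product. Lemma 2(a) shows that an element killed by a power of each of them is nilpotent. Apply this to each of the finitely many components of a family.

**Lifting in ample degrees.** Let $z\in\mathcal L(G)_\alpha$ with $\alpha$ ample. By induction, after replacing $z$ by a $p^k$-th power, its restriction to each proper subgroup $H$ lifts to some $z_H\in R(H)$. Lifts are unique up to nilpotents. So after a further power, the $z_H$ are compatible with restriction and conjugation.

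*We first extend the $z_H$ to $G$.* Let $\Phi$ be the Frattini subgroup. Let $W$ be the sum of the nontrivial characters of $G/\Phi$, and put $a=a_W$. Then $W^H\ne0$ exactly when $H\ne G$.

By Lemma 1, some $a^r$ with $r\ge1$ kills all $a$-power torsion in $P$. By Lemma 2(b), there are a power $q$ of $p$ and a class
$$b\in H_G^{q\alpha}\big(S((r+1)W)\big)$$
that restricts to $z_H^q$ on every orbit $G/H$. Since $\alpha$ is ample, we may enlarge $q$ so that $q\alpha-(r+1)W$ is positive.

The cofibre sequences $S(jW)_+\to S^0\to S^{jW}$ give exact sequences
$$H_G^{q\alpha}(\mathrm{pt})\to H_G^{q\alpha}(S(jW))\xrightarrow{\partial_j}H_G^{q\alpha-jW+\mathbb R}(\mathrm{pt})\xrightarrow{a^j}H_G^{q\alpha+\mathbb R}(\mathrm{pt}).$$
The class $\partial_{r+1}b$ lies in $P$ and is $a$-power torsion. By naturality,
$$\partial_1\big(b|_{S(W)}\big)=a^r\,\partial_{r+1}b=0.$$
So $b|_{S(W)}$ comes from a class $w\in R(G)_{q\alpha}$. Every proper subgroup $H$ fixes a point of $S(W)$, so $\operatorname{res}_Hw=z_H^q$.

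*We now correct $w$ on the remaining sections.* The class
$$y=z_{G,\Phi}^q-\Psi^\Phi w\in R(G/\Phi)$$
restricts to zero on every proper subgroup of $G/\Phi$. Its inflation restricts to zero on every proper subgroup $H$ of $G$, because $H\Phi\ne G$.

Since $\alpha$ is positive, $U=\alpha-\alpha^\Phi$ is an actual representation, and $U^\Phi=0$. Put
$$w'=w+a_U^q\operatorname{inf}(y).$$
Then $\operatorname{res}_Hw'=z_H^q$ for $H<G$, and $\Psi^\Phi w'=z_{G,\Phi}^q$. Every section $(H,K)$ has either $H<G$, or $H=G$ and $K\ge\Phi$. Hence $\Psi(w')=z^q$.

Proposition 3 now applies. ∎

## 6. Proof of Theorem C

We use Kapranov's model [Ka]. It presents $\overline M_{0,n+1}$ as the iterated blow-up of $\mathbb P(\mathbb A^n/\langle\mathbf 1\rangle)$, where $\mathbf 1=(1,\dots,1)$, along the subspaces
$$Z_I=\{y_i=y_j\text{ for all }i,j\in I\},\qquad 3\le|I|\le n-1.$$
Write $\epsilon_I$ for the exceptional divisors. The sections of $D=dh-\sum m_I\epsilon_I$ are the forms $F(y_1,\dots,y_n)$ of degree $d$ that are invariant under translation along $\mathbf 1$ and have multiplicity $\mu_I(F)\ge m_I$ along each $Z_I$. By translation invariance, $\mu_I(F)$ is the lowest total degree in the variables $y_i$, $i\in I$, of a monomial of $F$.

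For any form $F$ of degree $d$, put
$$f(x)=(x_1\cdots x_n)^dF(1/x_1,\dots,1/x_n).$$
This is a multiplicative bijection onto the forms of degree $(n-1)d$ with multiplicity at least $(n-2)d$ at each coordinate point. It preserves multiplicity at $\mathbf 1$. So $F$ is translation invariant exactly when $\operatorname{mult}_{\mathbf 1}f\ge d$.

Assume this holds. Let $\mathbf 1_I$ be the indicator vector of $I$, and substitute $x=\mathbf 1_I+\varepsilon z$ with $z$ generic. For $y_i=1/x_i$ we have $F(y)=\varepsilon^{-d}F(\varepsilon(y-\mathbf 1))$, where
$$\varepsilon(y_i-1)=\begin{cases}-\varepsilon^2z_i/(1+\varepsilon z_i)&i\in I,\\ (1-\varepsilon z_i)/z_i&i\notin I.\end{cases}$$
Counting orders in $\varepsilon$ gives
$$\operatorname{mult}_{\mathbf 1_I}f=(n-|I|-1)d+2\mu_I(F).$$

Each $\mathbf 1_I$ is an $\mathbb F_p$-point. Write $e_I$ for its exceptional class on $X_n$, and define
$$\iota D=(n-1)d\,h-(n-2)d\sum_ie_{\{i\}}-d\,e_{\{1,\dots,n\}}-\sum_{3\le|I|\le n-1}\big((n-|I|-1)d+2m_I\big)e_I.$$
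This map is linear and injective, and $F\mapsto f$ is the required isomorphism. The last assertion follows from Theorem A, since the image of $\delta$ has finite index. ∎

## 7. Proof of Theorem D

We begin with three reductions.

**(R1)** If $R(G)/\mathrm{nil}$ is finitely generated, so is $R(Q)/\mathrm{nil}$ for every quotient $Q$ of $G$. Indeed, inflation identifies $R(Q)$ with the part of $R(G)$ in degrees from the subgroup $\Lambda(Q)$. Restricting a grading to a subgroup preserves finite generation.

**(R2)** If $\operatorname{Cox}(X_n)$ is finitely generated, so is its regrading $N(E)$. Since $N(E)$ is integral over $R(E)/\mathrm{nil}$, the Artin–Tate lemma shows that $R(E)/\mathrm{nil}$ is finitely generated.

**(R3)** If $R(E)/\mathrm{nil}$ is finitely generated, then the effective cone of $X_n$ is rational polyhedral. Indeed, the degrees occurring in this domain form a finitely generated monoid. Its image under $\delta$ consists of effective classes. By Theorem A it contains a multiple of every effective class.

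In the geometric arguments below we extend scalars to $\overline{\mathbb F}_p$.

### 7.1 Groups that are not elementary abelian

Let $\Phi\ne1$ and $W$ be as in §5. Choose a representation $U\ne0$ with $U^\Phi=0$. For $j\ge0$ define $z\in\mathcal L(G)_{W-jU}$ by
$$z_{G,K}=\Psi^K(a_W),\qquad z_{H,K}=0\ \text{ for }H<G.$$
This family is compatible because $a_W$ restricts to zero on proper subgroups. Also $z_{G,G}=1$.

Let $M$ be the monoid of degrees in which $\Psi^G:R(G)_\alpha\to R(1)_{\alpha^G}$ is nonzero. By §5, $M$ contains a positive multiple of $W-jU$ for every $j$.

If $R(G)/\mathrm{nil}$ were finitely generated, $M$ would be too. Its real cone would then be closed and would contain $-U$. So $-mU\in M$ for some $m>0$. But $R(G)_{-mU}=\widetilde H^0(S^{mU}/G;\mathbb F_p)=0$, a contradiction.

### 7.2 Elementary abelian groups of large rank

By (R1) and (R3), it suffices to show that the effective cone of $X_n$ is not rational polyhedral in three cases.

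**The case $p=2$, $n=9$.** The pseudo-effective cone of $\overline M_{0,10}$ is not polyhedral in any characteristic [CLTU]. By Theorem C, the effective cone of $\overline M_{0,10}$ is a rational linear section of that of $X_9$.

**The case $p\ge5$, $n=3$.** Cheng and van Dobben de Bruyn [CD] prove the following. If $dm=p^e-1$, then the blow-up of $\mathbb P^2$ at the points $\{x^m=y^m=z^m\}$ contains a smooth rational curve of self-intersection $d(3-m)-1$.

Take $m=p-1\ge4$, so that these points are $\mathbb F_p$-rational. As $e$ varies, the strict transforms give infinitely many negative curves on $X_3$. They span distinct extremal rays.

**The case $p$ odd, $n=4$.** We use the configuration of the eight vertices of a cube, as in Totaro [To]. In suitable coordinates it consists of the four coordinate points and the four points
$$(1,1,1,1),\quad(1,1,-1,-1),\quad(1,-1,1,-1),\quad(1,-1,-1,1).$$
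Each quadruple is a basis in which the other quadruple has projective coordinates $\pm1$. The effective cone of the blow-up at these eight points is a linear image of that of $X_4$.

Consider a class of degree $d$, with multiplicities $m_i$ at the first quadruple and $m_i'$ at the second. Put $t=2d-\sum m_i$ and $t'=2d-\sum m_i'$. The Cremona substitution
$$f\mapsto f(1/x)\prod_ix_i^{d-m_i}$$
identifies its sections with those of the class $(d+t;\ m_i+t;\ m_i')$.

So the effective cone is preserved by a lattice involution that acts by $(t,t')\mapsto(-t,t'+2t)$. By symmetry it is also preserved by one that acts by $(t,t')\mapsto(t+2t',-t')$.

The first exceptional class is primitive and spans an extremal ray. Applying the two involutions alternately to it gives
$$(t,t')=(1,0),\ (-1,2),\ (3,-2),\ (-3,4),\ \dots$$
Hence there are infinitely many extremal rays.

### 7.3 The finitely generated cases

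**Rank at most $2$.** Reduction (R2) applies with $\operatorname{Cox}(X_n)$ replaced by
$$\bigoplus_{d,(m_L)}\{f\in S_d:\operatorname{mult}_Lf\ge m_L\text{ for all }L\}.$$
For $n\le1$ this is a polynomial ring. For $n=2$, vanishing to order $m$ at $L$ means divisibility by the $m$-th power of the linear form defining $L$. So two generators for each $L$ suffice: that linear form with $m_L=1$, and the constant $1$ with $m_L=-1$.

**Rank $3$, with $p=2$ or $3$.** Call the exceptional curves of $X_3$ and the strict transforms of the $\mathbb F_p$-lines *special*. They have self-intersections $-1$ and $-p$, and they span $\operatorname{Pic}X_3$, which has rank $p^2+p+2$. Their dual graph is the incidence graph of $\mathbb P^2(\mathbb F_p)$, which is bipartite of girth $6$.

Let $\mathcal C$ be the pointed rational polyhedral cone of classes that meet every special curve nonnegatively. Every $D\in\mathcal C$ has $D\cdot h\ge0$.

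*Claim. If $D$ spans an extremal ray of $\mathcal C$, then $D^2>0$ or $D$ is proportional to the class of a base-point-free pencil.*

The check is modelled on Vinberg's finite-volume criterion, which Heckman applied to Coxeter polytopes with these graphs.

The set $\Sigma$ of special curves orthogonal to $D$ spans $D^\perp$. The chains with self-intersections $(-1,-2)$ and $(-1,-3,-1,-3)$ are negative definite. So suppose first that every component of $\Sigma$ is a path, with at most two vertices if $p=2$ and at most four if $p=3$. Then $D^\perp$ is negative definite and $D^2>0$.

Otherwise $\Sigma$ contains a vertex together with $p$ of its neighbours, or $p=3$ and $\Sigma$ contains an induced path with five vertices. In each case that subgraph supports a member of one of the following linear systems $|F|$.

1. **A line with $p$ of its points.** Let $g$ be its remaining point, and put $F=h-e_g$. The $p+1$ lines through $g$ give $p+1$ members, with $p+1$ components each.

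2. **A point with $p$ of its lines.** Let $\ell$ be its remaining line, and put $F=ph-\sum_{g\notin\ell}e_g$. Each $g\in\ell$ gives a member, namely $pe_g$ plus the $p$ other lines through $g$.

3. **A path point–line–point–line–point.** The other four points of the two lines form a quadrangle $Q$. Put $F=2h-\sum_{g\in Q}e_g$. The three pairs of opposite sides give three members, which are chains with multiplicities $(1,1,2,1,1)$.

4. **A path line–point–line–point–line.** The intersection of the two end lines and the other two points of the middle line form a triangle $T$. Let $Q$ be the four points off its sides, and put $F=4h-2\sum_{g\in T}e_g-\sum_{g\in Q}e_g$. For each vertex of $T$, take twice the opposite side and the two lines through the vertex that are not sides. This gives three members, which are chains with multiplicities $(1,3,2,3,1)$.

In every case $F^2=0$. The listed members are connected, consist of special curves, and share no component. So they are pairwise disjoint, and two of them span a base-point-free pencil.

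By Zariski's lemma, if the members have $n_i$ components, these components span a space of dimension $1+\sum(n_i-1)=p^2+p+1$. That space is therefore $F^\perp$. Since $D\in\mathcal C$ and $D\cdot F=0$, the class $D$ is orthogonal to all of these components. So $D$ is proportional to $F$, which proves the claim.

By the claim and the Hodge index theorem, any two classes in $\mathcal C$ have nonnegative intersection. Every irreducible curve that is not special lies in $\mathcal C$. Hence $\mathcal C$ is the nef cone.

A nef and big class on a projective surface over $\overline{\mathbb F}_p$ is semiample [Ke]. So all extremal rays of $\mathcal C$ are semiample, and hence so are all its integral classes. The multisection ring of finitely many semiample line bundles is finitely generated [HuK, Lemma 2.8]. Thus $\bigoplus_{D\in\mathcal C}H^0(X_3,D)$ is finitely generated.

An effective class outside $\mathcal C$ has a special curve as a fixed component. So this ring and the equations of the special curves generate $\operatorname{Cox}(X_3)$. Now apply (R2). ∎
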